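\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MN}{\mathcal{N}}
\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\area}{Area}

\begin{document}
\title{Tameness of negatively curved 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Marden asked whether a complete hyperbolic 3-manifold with finitely generated fundamental group must be \emph{tame}, that is, the interior of a compact manifold \cite{Mar}. Agol \cite{Ag04} and Calegari--Gabai \cite{CG} showed that it must. We determine how much negative curvature this conclusion requires. Let $k$ be a positive nonincreasing function. Consider complete negatively curved 3-manifolds with finitely generated fundamental group whose sectional curvatures at distance $r$ from a base point are at most $-k(r)$ for large $r$. We prove in theorem \ref{tame} that all of them are tame if
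\begin{equation}\label{div}
\int_0^\infty r\,k(r)\,dr=\infty .
\end{equation}
There is no lower curvature bound and no hypothesis on the cusps. We prove in theorem \ref{wild} that whenever the integral converges, one of them is not tame, and that it may be chosen with $-1\le\sec<0$.

The earlier results in variable negative curvature assume pinching. Bonahon's theorem on freely indecomposable groups \cite{Bon} was extended to pinched metrics by Canary \cite{Ca93}. Agol's theorem covers pinched metrics with hyperbolic cusps, and Bowditch \cite{Bow}, building also on \cite{CG} and on Soma's proof \cite{Som}, treated all pinched metrics. For $-1\le\sec\le0$, tameness is known when the injectivity radius tends to zero at infinity, by Schroeder \cite[Appendix 2]{BGS}; Qian has recently extended this to synthetic curvature bounds \cite{Qian}. Scott--Tucker \cite{ST} and Freedman--Gabai \cite{FG} constructed wild manifolds which are covered by $\RR^3$ and have finitely generated fundamental group, but these constructions are purely topological.

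Belegradek's survey \cite[Question 2.6]{Be} records the tameness problem as open under each of the hypotheses $\sec\le-1$, $-1\le\sec\le0$ and $\sec\le0$. Our theorems settle all three: the answer is yes for the first and no for the other two. They also show, for instance, that the bound $\sec\le-1/(r^2\log r)$ forces a negatively curved manifold with finitely generated fundamental group to be tame, while $\sec\le-1/(r\log r)^2$ does not. Condition \eqref{div} is the one that Eberlein and O'Neill found to imply visibility \cite{EO}.

The argument runs as follows. Without a lower curvature bound there is no Margulis lemma, a whole surface group may be parabolic, and the usual diameter bound for surfaces is unavailable. In its place, section \ref{levels} shows that a straightened surface meets some level set of a distance function in curves much shorter than the level. In sections \ref{unwrap} and \ref{cores} we cut along these curves to exhaust the manifold by submanifolds with the rational homology of a core. In sections \ref{products}--\ref{tameness} the same curves show that the regions between these submanifolds are eventually products. Sections \ref{fibering}--\ref{example} contain the wild example and are independent of the rest. It is the end sum of two copies of $S\times\RR$, for a closed surface $S$, along knotted rays. An appendix verifies a curvature bound for covers branched over a graph.

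Several ideas come from the proofs in the hyperbolic case. Passing to a cover of the complement of a link and then restoring the link is from \cite{Ag04}. Wrapping a surface around a geodesic barrier is from \cite{CG}, and doing so in a singular branched cover is from \cite{Som}. The uses of the singular Thurston norm and of compressible curves follow \cite{CG} and Souto \cite{Sou}. We use the hyperbolic theorem itself, through Simon's conjecture, so we do not obtain a new proof of it. The example rests on Agol's virtual fibering theorem, and its metric is related to Heintze's doubling of cusps and to the Gromov--Thurston $2\pi$ theorem.

\section{Definitions}

A \emph{profile} is a nonincreasing function $k:[0,\infty)\to(0,\infty)$. It is \emph{divergent} if \eqref{div} holds. A connected Riemannian 3-manifold $M$ \emph{has profile $k$} if it is complete, $\sec<0$ everywhere, and, for some $o\in M$, the inequality $\sec\le-k(d(o,x))$ holds at all $x$ outside a compact set. Replacing $k(r)$ by $\min\{\epsilon,k(r+c)\}$ preserves divergence, so a divergent profile may be assumed to bound the curvature everywhere.

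We write $\G=\pi_1M$ and let $X$ be the universal cover. Since $X\cong\RR^3$, the manifold $M$ is $P^2$-irreducible. If $\G$ is finitely generated then it is finitely presented \cite{Sc}. We use Tucker's criterion \cite{Tu}: a $P^2$-irreducible 3-manifold without boundary is tame if and only if every component of the complement of every compact subpolyhedron has finitely generated fundamental group. In particular tameness descends from finite covers.

The displacement function $d_g(x)=d(x,gx)$ of an isometry of a $\CAT(0)$ space is convex. A nontrivial $g\in\G$ is \emph{axial} if $d_g$ attains its infimum on $X$. Since $\sec<0$, the minimum set is then a single line, and it is also the minimum set for every nonzero power of $g$.

For a closed orientable surface $S$, possibly disconnected, $\chi_-(S)$ is the sum of $-\chi$ over the components which are not spheres. A compact subsurface is \emph{essential} if its boundary curves are essential. It may be empty or disconnected.

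\section{Balanced graphs}\label{graphs}

\begin{definition}
A finite union $L\subset M$ of geodesic segments is a \emph{balanced graph} if at each of its points the directions along $L$ do not lie in an open hemisphere. Let $Z$ be the union of all balanced graphs in $M$.
\end{definition}

Closed geodesics are balanced. So are finite unions of balanced graphs, and so is the result of adding a geodesic segment with both ends on a balanced graph. Hence the preimage of $Z$ in $X$ is convex.

\begin{lemma}\label{reduction}
Suppose that $M$ has a divergent profile and $\G$ is finitely generated. Either $M$ is tame, or $\G$ is not cyclic, $M$ contains a closed geodesic, and every compact subset of $M$ is carried into $\Int Z$ by a homeomorphism of $M$.
\end{lemma}

\begin{proof}
By \cite[Proposition 5.9]{EO}, $X$ is a visibility manifold. By the classification in \cite{EO} (see also \cite[\S3]{Be}), a visibility manifold without closed geodesics is a product of a manifold with $\RR$. In our case the first factor is a surface of finite type, so $M$ is tame. If $\G$ is cyclic and there is a closed geodesic, then $M$ is a vector bundle over a circle. Assume that neither case occurs, so that $Z\neq\emptyset$.

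The relative interior $Z^\circ$ of $C=\overline Z$ is a totally geodesic submanifold contained in $Z$, and a geodesic from a point of $C$ to a point of $Z^\circ$ enters $Z^\circ$ immediately \cite[\S1]{ChG}. Let $\pi:M\to C$ be induced by the nearest point projection in $X$. The open set $T=\pi^{-1}(Z^\circ)$ is the exponential image of the normal bundle of $Z^\circ$.

Claim: for compact sets $K_0\subset T$ and $K\subset M$, some homeomorphism of $M$ fixes $K_0$ and carries $K$ into $T$.

Let $O$ be a compact neighborhood of $\pi(K_0)$ in $Z^\circ$. Cover $\pi(K)-Z^\circ$ by finitely many small balls missing $\pi^{-1}(O)$. In each ball, push points along geodesics towards a point of $Z^\circ$. The composition $\psi$ of these pushes maps $\pi(K)$ into $Z^\circ$. Now shrink each fiber of $\pi$ radially, by a continuous factor which is $1$ over $\pi(K_0)$ and very small outside $O$. This moves the part of $K$ not lying over $O$ into the neighborhood $\psi^{-1}(T)$ of $\pi(K)$. Following it by $\psi$ proves the claim.

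Applying the claim repeatedly gives homeomorphisms of $M$ which are eventually constant on each compact subset of $T$ and converge to a homeomorphism $T\to M$. If $\dim Z\le2$, then $T$ is a vector bundle over a curve or a surface of finite type, so $M$ is tame. Otherwise $T=\Int Z$.
\end{proof}

From here through section \ref{meridians}, $M$ is orientable and noncompact and satisfies the hypotheses and the second alternative of lemma \ref{reduction}.

Call a balanced graph $L$ \emph{full} if it is connected, contains a closed geodesic, and $\pi_1L\to\G$ is onto. Every finite graph with geodesic edges and with vertices in $Z$ lies in a full graph. Whenever a full graph $L$ has been chosen, we change the metric near its vertices by lemma \ref{vertices}, so that it has constant curvature there. The graph stays balanced. We let $\MN$ be a regular neighborhood of $L$, put $\rho=d(\cdot,L)$, and choose a divergent profile $k$ with $\sec\le-k(\rho)$ everywhere.

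\section{Partial covers}

\begin{definition}
A \emph{partial cover} is a connected manifold $V$ with a local isometry $p:V\to M$ which is a covering over $M-L$, and such that each component of $p^{-1}(\MN)$ covers either $\MN$ or $\MN-L$. The components of $p^{-1}(L)$ are the \emph{lifts} of $L$.
\end{definition}

For example, $M-L$ is a partial cover. Passing to a covering space, or deleting a lift of $L$, turns one partial cover into another. The next lemma is proved in the appendix.

\begin{lemma}\label{cat}
The universal cover $\wt V$ of a partial cover is an open dense subset of a complete $\CAT(0)$ space $Y$, on which $\pi_1V$ acts by isometries. The map $\wt V\to X$ extends to an equivariant 1-Lipschitz map $Y\to X$, and the points of $Y-\wt V$ lie over $L$. Moreover:
\begin{enumerate}
\item the closed unit ball about $y\in Y$ is $\CAT(-k(\rho(y)+2))$;
\item every point of $Y$ has arbitrarily small neighborhoods which meet $\wt V$ in a contractible set, and $V$ is aspherical.
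\end{enumerate}
\end{lemma}

Here and below $\rho$ is pulled back to $Y$. Suppose that $\Si\to V$ is a map of a closed surface. By (2), any equivariant map $\wt\Si\to Y$ can be uniformly approximated by equivariant maps into $\wt V$. These descend to maps $\Si\to V$ homotopic to the given one.

\section{Short level curves}\label{levels}

\begin{lemma}\label{triangle}
Every geodesic triangle in $Y$ with distinct vertices is spanned by a 1-Lipschitz map $f$ from a piecewise Riemannian disk, preserving arclength on the boundary, with $\int k(\rho\circ f+3)\,dA\le2\pi$.
\end{lemma}

\begin{proof}
Let $\delta(T)\in[0,\pi]$ be $\pi$ minus the sum of the Alexandrov angles of a triangle $T$. Call $T$ degenerate if a vertex lies on the opposite side. A median cuts a nondegenerate $T$ into triangles $T_1,T_2$ with distinct vertices. The triangle inequality for angles gives $\delta(T_1)+\delta(T_2)\le\delta(T)$.

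If all sides of $T$ have length at most $D$, then by the $\CAT(0)$ inequality the median to a side longer than $0.9D$ is shorter than $0.9D$. So finitely many cuts divide the given triangle into pieces, each of which is degenerate or has sides of length at most $1$. The sum of $\delta$ over the pieces is at most $\pi$.

Let $T$ be a nondegenerate piece with a vertex $y$, and put $\kappa=k(\rho(y)+2)$. By Reshetnyak's majorization theorem \cite{Re}, $T$ is spanned by a 1-Lipschitz map $f$ from its solid comparison triangle $\overline T$ of curvature $-\kappa$. We have $k(\rho\circ f+3)\le\kappa$ on $\overline T$, and $\kappa\area(\overline T)\le\delta(T)$ by angle comparison and Gauss--Bonnet. A degenerate piece is spanned by a 1-Lipschitz map from a spherical lune of arbitrarily small area. Glue these disks together.
\end{proof}

\begin{lemma}\label{short}
There are constants $s_1$ and $A_1$, depending only on $k$ and an integer $g$, with the following property. Let $\Si\to V$ be a $\pi_1$-injective map of a closed orientable surface of genus between $1$ and $g$ to a partial cover. Fix a one-vertex triangulation of $\Si$, a lift of its vertex to $\wt\Si$, and a point $y\in\wt V$. Then there are
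\begin{itemize}
\item a Riemannian metric on $\Si$,
\item an equivariant 1-Lipschitz map $f:\wt\Si\to Y$ sending the chosen vertex to $y$ and edges to geodesics,
\item a number $s\in[10,s_1]$ and a compact subsurface $B\subset\Si$,
\end{itemize}
such that $\rho\circ f\le s+1$ on $B$, $\rho\circ f\ge s-1$ on $\Si-\Int B$, and
\[
\length(\partial B)\le s/10,\qquad \area(B)\le A_1 .
\]
\end{lemma}

\begin{proof}
The group $\pi_1\Si$ acts freely on the orbit of $y$, so each triangle has distinct vertices in $Y$. Fill in the triangles by lemma \ref{triangle}; there are at most $4g-2$ of them. Increase the resulting metric to a smooth one, with an arbitrarily small increase in area. Then $\int_\Si k(\rho\circ f+3)\,dA\le A:=8\pi g$.

Choose a smooth function $h$ on $\Si$ with $|h-\rho\circ f|\le1$ and $|\nabla h|\le2$. By the coarea formula,
\[
\int_{10}^\infty k(s+4)\length(h^{-1}(s))\,ds\le2A .
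\]
Since $k$ is divergent, we may choose $s_1$ with $\int_{10}^{s_1}k(s+4)\,(s/10)\,ds>2A$. Then some regular value $s\in[10,s_1]$ has $\length(h^{-1}(s))\le s/10$. Put $B=\{h\le s\}$ and $A_1=A/k(s_1+4)$.
\end{proof}

\section{Unwrapping the graph}\label{unwrap}

We next find a partial cover in which one lift of $L$ lies in a compact core and the other lifts have no short essential loops nearby. We need Simon's conjecture: a cover with finitely generated fundamental group of a compact orientable irreducible 3-manifold has tame interior. Long and Reid deduced this from Simon's work, geometrization and the hyperbolic tameness theorem; see \cite[\S9]{Ca08}.

\begin{lemma}\label{unwrapping}
Let $K_1\supset\MN$ be a compact connected submanifold of $M$, and let $\ell>0$. There is a partial cover $p:V'\to M$, with a lift $L_0$ mapping homeomorphically to $L$, such that:
\begin{enumerate}
\item $L_0$ lies in the interior of a compact submanifold $W\subset V'$ which is homotopy equivalent to $M$;
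\item every other lift of $L$ is noncompact;
\item a component of $p^{-1}(K_1)$ containing another lift is a covering space of $K_1$ disjoint from $L_0$, and its loops of length at most $\ell$ are null-homotopic in $V'-L_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite set $\mathcal S\subset\G-\{1\}$ which contains an axial element $g_0$, and contains a conjugate of every nontrivial element represented by a loop in $K_1$ of length at most $\ell$.

Let $\wt L\subset X$ be the preimage of $L$. If $g\in\mathcal S$ is not axial, then $d_g$ has no minimum on $X$. It does have a minimum on $\wt L$, because $L$ is compact and only finitely many conjugates of $g$ move a point of a given compact set a bounded distance. So we may choose $x_g\in X$ with
\begin{equation}\label{deep}
d_g(x_g)<\min_{\wt L}d_g .
\end{equation}

Choose compact connected submanifolds $K_1\subset K_2\subset K_3$ so that the kernel of $\pi_1K_i\to\G$ dies in $\pi_1K_{i+1}$ for $i=1,2$. This is possible since $\G$ is finitely presented. We also require that $\Int K_2$ contain the closed geodesics of the axial elements of $\mathcal S$, and the images of the segments $[x_g,gx_g]$ for the others.

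The set $K_3-L$ lifts to the cover of $M-L$ corresponding to the image of $\pi_1(K_3-L)$. Restore $L$ in this lifted copy. The result is a partial cover $V$ containing $K_3$, with a single lift of $L$. Let $\Pi=\pi_1V$, and let $r:\Pi\to\G$ be the natural map. It carries the image of $\pi_1K_2$ isomorphically onto $\G$, and we identify the two groups. Thus $\Pi=\ker r\rtimes\G$.

The preimage of $K_2\subset V$ in $\wt V$ is the disjoint union of the sets $h\wt K_2$, $h\in\ker r$. Here $\wt K_2$ is $\G$-invariant and maps homeomorphically onto the preimage of $K_2$ in $X$. We regard the connected sets $\wt L\subset\wt K_1$ as subsets of $\wt K_2$. Put $V'=\wt V/\G$ and $L_0=\wt L/\G$.

To prove (1), apply the relative core theorem \cite{McC} to $V-\Int\MN$ and add $\MN$ back. This gives a compact core of $V$ containing $\MN$. Since $V$ is aspherical, we may take the core to be irreducible. Its preimage in $V'$ is its cover with group $\G$. That cover has tame interior, so a large compact piece of it will serve as $W$.

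Claim: if $h\in\ker r$ commutes with some $g\in\mathcal S$, or with a nonzero power of an axial $g\in\mathcal S$, then $h=1$.

Let $Y$ be the space associated with $V$. Suppose first that $g$ is not axial, and let $y\in\wt K_2$ lie over $x_g$. Then $d_g(hy)=d_g(y)\le d_g(x_g)$. By convexity, $d_g\le d_g(x_g)$ along $[y,hy]$. By \eqref{deep}, this segment has no point over $L$, so it projects to a geodesic in $X$. Its endpoints have the same image, since $r(h)=1$. Hence $hy=y$, and $h=1$.

Suppose next that $g$ is axial and $h$ commutes with $g^n$. The axis of $g$ lifts to a line $\alpha\subset\wt K_2$. For $y\in\alpha$, the same convexity argument shows that $[y,hy]$ projects into the minimum set of $g^n$ in $X$, which is the axis. The map $Y\to X$ is a local homeomorphism along the closed set $\alpha$, so $[y,hy]\subset\alpha$. It is injective on $\alpha$, so again $hy=y$. This proves the claim.

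The other lifts of $L$, and the components in (3), are the quotients of $h\wt L$ and $h\wt K_1$ by $\G\cap h\G h^{-1}$, for $1\ne h\in\ker r$. Applying $r$ shows that this group is the centralizer of $h$ in $\G$. It contains no nonzero power of $g_0$, so it has infinite index, which gives (2). It contains no conjugate of an element of $\mathcal S$, so a loop as in (3) lifts to a closed loop in $h\wt K_1$. That loop is null-homotopic in $h\wt K_2$, whose image in $V'$ misses $L_0$.
\end{proof}

\section{Exhaustion by homology cores}\label{cores}

A \emph{homology core} is a compact connected 3-dimensional submanifold $R\subset M$ such that $\pi_1R\to\G$ is onto, $M-R$ has no bounded component, and $R\to M$ is a rational homology equivalence.

\begin{lemma}\label{euler}
Let $K\subset M$ be a compact connected polyhedron with $\pi_1K\to\G$ onto. Let $S\subset M-K$ be a closed embedded orientable surface such that the component of $M-S$ containing $K$ is bounded. Then $\chi_-(S)\ge-2\chi(M)$. If equality holds, then $K$ lies in a homology core.
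\end{lemma}

\begin{proof}
Let $R$ be the closure of the component containing $K$, together with the bounded components of its complement. Then $\partial R\subset S$. No component of $\partial R$ is a sphere, since $M$ is irreducible and $\G\ne1$. The map $H_1(R)\to H_1(M)$ is onto, and $H_2(R)\to H_2(M)$ is injective because $H_3(M,R)=0$. So $\chi(R)\le\chi(M)$, with equality only if both maps are rational isomorphisms. Finally, $\chi_-(S)\ge\chi_-(\partial R)=-2\chi(R)$.
\end{proof}

\begin{theorem}\label{exhaustion}
Every compact subset of $M$ lies in a homology core.
\end{theorem}

\begin{proof}
By lemma \ref{reduction}, it suffices to treat a compact connected submanifold $K\subset\Int Z$ with $\pi_1K\to\G$ onto. Triangulate $K$. After a small isotopy its 1-skeleton $K^{(1)}$ is piecewise geodesic, and so lies in a full graph $L$. Take $s_1$ and $A_1$ from lemma \ref{short} with $g=b_1(M)$. Apply lemma \ref{unwrapping} with $K_1\supset\{\rho\le s_1+2\}$ and $\ell=(2A_1+2s_1^2)^{1/2}$.

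Let $V''=V'-L_0$, and let $\MN_0$ be the lift of $\MN$ around $L_0$. Compress $\partial W$ in $V''$ as far as possible, and discard spheres, which are null-homologous since $V''$ is aspherical. We obtain a surface $S$ homologous to $\partial\MN_0$ in $V''$, with
\[
\chi_-(S)\le\chi_-(\partial W)=-2\chi(M).
\]
Its components are $\pi_1$-injective in $V''$ and have genus at most $g$.

Claim: each component $\Si$ of $S$ can be homotoped in $V''$ off all lifts of $L$.

Apply lemma \ref{short} to $\Si\to V''$. Every point that $f$ sends to a lift of $L$ belongs to $B$. Let $B_0$ be a component of $B$ containing such a point. Then $f$ maps $B_0$ into one of the components in lemma \ref{unwrapping}(3). So every loop in $B_0$ of length at most $\ell$ is inessential in $\Si$. In particular, each curve of $\partial B_0$ bounds a disk in $\Si$.

Suppose that $B_0$ has positive genus. Capping it off by round hemispheres gives a closed surface of area at most $A_1+s_1^2$. A closed orientable surface of positive genus and area $A$ has a homologically nontrivial loop of length at most $\sqrt{2A}$ \cite[Chapter 4]{Gr99}. This loop can be pushed out of the hemispheres without becoming longer. It is then a loop in $B_0$ of length at most $\ell$ which is essential in $\Si$, a contradiction. So $B_0$ is planar. Since $\Si$ is not a sphere, $B_0$ lies in a disk bounded by one of its boundary curves.

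The maximal disks arising in this way are disjoint. Redefine $f$ equivariantly on their lifts by coning the boundary curves in $Y$. These curves have length at most $s/10$ and lie in $\{\rho\ge s-1\}$, so the cones lie in $\{\rho>0\}$. A close approximation of the new map by a map into $V''$ proves the claim.

Let $\Lambda$ be the union of the lifts of $L$ in $V''$. It has no compact component, so $H_3(V'',V''-\Lambda)\cong H^0_c(\Lambda)=0$. Therefore the homotoped surface is homologous to $\partial\MN_0$ in $V''-\Lambda$. Projecting it, we get a singular surface in $M-L$ which is homologous to $\partial\MN$ and has $\chi_-\le-2\chi(M)$. The singular and embedded Thurston norms agree \cite[Corollary 6.18]{Ga}, so there is an embedded surface with the same two properties.

Surger this surface along the 2-simplices of $K$, and discard the components inside 3-simplices. This neither increases $\chi_-$ nor changes the class in $H_2(M-K^{(1)})$. The result misses $K$ and meets every proper ray leaving $K$. Lemma \ref{euler} finishes the proof.
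\end{proof}

\section{Homology products}\label{products}

Fix a full graph $L$, and an exhaustion of $M$ by homology cores $R_i$ with $L\subset\Int R_1$ and $R_i\subset\Int R_{i+1}$. Since $H_*(R_j,R_i;\QQ)=0$, excision and duality show that each component of $R_j-\Int R_i$ is a rational homology product between one component of $\partial R_i$ and one component of $\partial R_j$.

Fix one of the finitely many components $E_{1\infty}$ of $M-\Int R_1$. Let $\Si_i=\partial R_i\cap E_{1\infty}$. These surfaces are connected and all have the same genus. Let $E_{ij}$ be the region between $\Si_i$ and $\Si_j$, and let $E_{i\infty}$ be the region beyond $\Si_i$. These regions are irreducible.

\begin{lemma}\label{injective}
The surface $\Si_i$ is $\pi_1$-injective in $M-L$. If it is a torus, then it is $\pi_1$-injective in $M$.
\end{lemma}

\begin{proof}
Suppose that $\Si_i$ is a torus which compresses in $M$. The side containing $L$ is then a solid torus or lies in a ball, since $M$ is irreducible and the other side is noncompact. This makes $\G$ cyclic, contrary to assumption. If the genus is at least $2$, a compression in $M-L$ would lower $\chi_-(\partial R_i)=-2\chi(M)$, contradicting lemma \ref{euler}.
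\end{proof}

For the rest of this section and the next, assume that the genus is at least $2$. Homotopies of loops are free homotopies.

\begin{lemma}\label{return}
Two loops in the same boundary component of $E_{ij}$ which are homotopic in $E_{ij}$ are homotopic in that component. Consequently, essential loops in $\Si_i$ and $\Si_j$ which are homotopic in $E_{1\infty}$ are homotopic in $E_{ij}$.
\end{lemma}

\begin{proof}
Let $\Si$ be the boundary component. For a suitable prime $p$, the inclusion $\Si\to E_{ij}$ is an isomorphism on homology with $\ZZ/p$ coefficients. By Stallings' theorem \cite{St}, it induces an isomorphism on the pro-$p$ completions of the fundamental groups. The two loops are therefore conjugate in every finite $p$-quotient of $\pi_1\Si$. Paris proved that this implies conjugacy in $\pi_1\Si$ \cite{Pa}.

For the second statement, make the homotopy transverse to $\Si_i\cup\Si_j$ and remove inessential circles by lemma \ref{injective}. Each excursion from $E_{ij}$ is now an annulus with both ends on the same surface, and may be replaced by a homotopy in that surface.
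\end{proof}

\begin{lemma}\label{window}
There is an essential subsurface $F_{ij}\subset\Si_i$, and an embedded product $F_{ij}\times[0,1]\subset E_{ij}$ joining it to a subsurface of $\Si_j$, with the following property. An essential loop in either boundary component which is homotopic in $E_{ij}$ to the other component is homotopic, within its own component, into the corresponding end of the product.
\end{lemma}

\begin{proof}
Every essential singular annulus in $E_{ij}$ is homotopic into the characteristic submanifold \cite{JS,Jo}. Consider those components of it which meet both $\Si_i$ and $\Si_j$. The $I$-bundles among them are products, and we keep them. Each Seifert fibered one meets $\partial E_{ij}$ in fibered annuli, and by lemma \ref{return} those in the same boundary component are parallel. Replace it by a neighborhood of one fibered annulus running from $\Si_i$ to $\Si_j$.
\end{proof}

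\section{Compressible curves}\label{meridians}

\begin{lemma}\label{meridian}
There is an index $b$ with the following property. Let $j>b$, and let $\mu\subset\Si_j$ be an essential simple closed curve which is null-homotopic in $M$. Then some loop in $\Si_j$ is homotopic into $R_b$ in $M-L$ and cannot be homotoped off $\mu$ in $\Si_j$.
\end{lemma}

\begin{proof}
Take $s_1$ from lemma \ref{short} for the common genus, and choose $b$ with $R_b\supset\{\rho\le s_1+2\}$. Write $\Si=\Si_j$, and let $Y$ be the space associated with $V=M-L$. Choose a one-vertex triangulation of $\Si$ having $\mu$ as an edge, and regard $\mu$ also as an element of $\pi_1\Si$. Let $\tau=\inf_Yd_\mu$, and choose $y\in\wt V$ with $d_\mu(y)\le\tau+1$. Lemma \ref{short} gives $f$, $s$ and $B$. Every loop in $B$ is homotopic into $R_b$ in $M-L$. We suppose that every loop in $B$ can be homotoped off $\mu$, and derive a contradiction.

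Let $\wt\mu\subset\wt\Si$ be the $\mu$-invariant lift of the edge. The geodesic $[y,\mu y]$ projects to a closed loop in $X$, so it must have a point over $L$. Let $x\in\wt\mu$ be a point with $\rho(f(x))=0$.

Consider the tree dual to the lifts of the curves of $\partial B$. The point $x$ lies in a lift of a component $B_0$ of $B$, which is a vertex $w$ of this tree. The element $\mu$ fixes some vertex, since the curve $\mu$ can be homotoped off $\partial B$.

Suppose that $\mu$ fixes $w$. Then $\mu$ is homotopic into $B_0$. As it can be homotoped off every loop in $B_0$, it is homotopic to a curve $c$ of $\partial B_0$. The loop $f(c)$ is null-homotopic in $M$, has length at most $s/10$, and lies in $\{\rho\ge s-1\}$. Coning it off in $X$ shows that it is null-homotopic in $M-L$. This contradicts lemma \ref{injective}.

So $\mu$ moves $w$. The first edge on the path from $w$ to the fixed set of $\mu$ is a lift $\wt c$ of a curve $c\subset\partial B$. It is not $\mu$-invariant, and it separates $x$ from both $\mu x$ and $\mu^{-1}x$. Let $\alpha$ be the closure of the component of $\wt\mu-\wt c$ containing $x$. Its endpoints $q_1,q_2$ lie on $\wt c$, and it spans at most two periods of $\wt\mu$.

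The path $f(\alpha)$ has length at least $2(s-1)$. It extends to a path covering exactly two periods, which has length at most $2\tau+2$ and has endpoints at distance at least $2\tau$. Hence
\begin{equation}\label{long}
d(f(q_1),f(q_2))\ge2s-4 .
\end{equation}

On the other hand, $q_1$ and $q_2$ are joined in $\wt c$ by an arc no longer than $c$. This is clear if $\wt c$ is a circle. Otherwise let $\gamma$ generate the stabilizer of $\wt c$. If the arc were longer than $c$, then $\alpha$ and $\gamma\alpha$, which lie on the same side of $\wt c$, would have interlaced endpoints and would intersect. Since $\mu$ is simple, this forces $\gamma\wt\mu=\wt\mu$. Then $\gamma=\mu^{\pm1}$, whereas $\wt c$ is not $\mu$-invariant. Thus $d(f(q_1),f(q_2))\le s/10$, contradicting \eqref{long}.
\end{proof}

\section{Tameness}\label{tameness}

\begin{theorem}\label{tame}
Let $M$ be a 3-manifold with a divergent profile and finitely generated fundamental group. Then $M$ is tame. In particular, every complete 3-manifold with $\sec\le-1$ and finitely generated fundamental group is tame.
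\end{theorem}

\begin{proof}
The orientation cover also has a divergent profile. So we may assume that $M$ is orientable and noncompact and satisfies the second alternative of lemma \ref{reduction}. With the notation of section \ref{products}, it suffices to show that some $E_{a\infty}$ is homeomorphic to $\Si_a\times[a,\infty)$.

Claim: there are an index $a$, an essential subsurface $F\subset\Si_a$, and a properly embedded product $\Phi=F\times[a,\infty)\subset E_{a\infty}$ with $\Phi\cap\Si_a=F$, such that no essential simple closed curve of $\Si_a$ disjoint from $F$ is null-homotopic in $M$.

For tori we take $F=\emptyset$, by lemma \ref{injective}. Otherwise take $b$ from lemma \ref{meridian}. A loop which is homotopic from $\Si_b$ to $\Si_{j+1}$ is also homotopic to $\Si_j$. So the subsurfaces $F_{bj}\subset\Si_b$ decrease with $j$, up to isotopy. Their Euler characteristics and their numbers of nonparallel boundary curves are bounded. Hence there is $a>b$ such that they carry the same homotopy classes of loops for all $j\ge a$. Let $F\subset\Si_a$ be the upper end of $F_{ba}\times[0,1]$.

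Every loop in $F$ is homotopic in $E_{1\infty}$ into $\Si_j$ for every $j\ge a$. Suppose that $F$ has been extended to a product running through $E_{aj}$, with upper end $F_j\subset\Si_j$. By lemmas \ref{return} and \ref{window}, every loop in $F_j$ is homotopic in $\Si_j$ into $F_{j,j+1}$. So $F_j$ is isotopic into $F_{j,j+1}$, and the product extends through $E_{j,j+1}$. This constructs $\Phi$.

If an essential loop in $\Si_a$ is homotopic into $R_b$ in $M-L$, then stopping the homotopy at $\Si_b$ shows that it is homotopic into $\Si_b$ in $E_{b\infty}$. By lemmas \ref{return} and \ref{window}, it is homotopic in $\Si_a$ into $F$. The last assertion of the claim now follows from lemma \ref{meridian}.

Consider the properly embedded two-sided surface
\[
S=(\Si_a-\Int F)\cup(\partial F\times[a,\infty)) .
\]
By the claim and the loop theorem, its components are $\pi_1$-injective in $M$. They split $M$ into one piece containing $R_a\cup\Phi$, and the closures $O$ of the components of $E_{a\infty}-\Phi$. The fundamental group of the first piece maps onto $\G$. In the resulting graph of groups, each $O$ must therefore be attached along a single component of $S$, and that component must carry all of $\pi_1O$.

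By van Kampen's theorem, $\pi_1\Si_a\to\pi_1E_{a\infty}$ is onto, and so it is an isomorphism. Each $\pi_1E_{aj}$ injects into $\pi_1E_{a\infty}$, so $\pi_1\Si_a\to\pi_1E_{aj}$ is an isomorphism too. Thus $E_{aj}$ is a product \cite[Theorem 10.2]{He}. The same argument then applies to each $E_{j,j+1}$ with $j\ge a$, and $E_{a\infty}\cong\Si_a\times[a,\infty)$.
\end{proof}

\section{Drilling and fibering}\label{fibering}

We turn to the wild example. Its topology comes from a fibered manifold containing a link which cannot be made transverse to the fibers. Write $x_Q$ for the Thurston norm on $H^1(Q;\RR)$. It is continuous, is realized by fibers \cite{Th86}, and is multiplied by the degree in a finite cover \cite[Corollary 6.13]{Ga}.

\begin{lemma}\label{knot}
There is a knot $J\subset S^2\times S^1$ with hyperbolic complement which meets a sphere $S^2\times\{\mathrm{pt}\}$ transversely in three points, with algebraic intersection number $1$.
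\end{lemma}

\begin{proof}
In $S^2\times[0,1]$ take three arcs: one joining the two boundary spheres, and one with both ends on each sphere. Place the endpoints so that the arcs close up to a knot. By Myers' theorem \cite[Theorem 1.1]{My}, they are homotopic rel endpoints to arcs whose exterior is irreducible, boundary-irreducible, anannular and atoroidal. Gluing the two pairs of pants together preserves these properties \cite[Lemma 2.1]{My}. Thurston's hyperbolization theorem now applies.
\end{proof}

Let $E$ be the exterior of $J$, and let $\phi$ be the class dual to the sphere. Then $\phi(J)=1$, and $x_E(\phi)\ge1$ because $E$ is hyperbolic. For large $n$, the orbifold $\mathcal O_n$ with underlying space $S^2\times S^1$ and cone angle $2\pi/n$ along $J$ is hyperbolic, by Thurston's Dehn filling theorem. We write $\phi$ also for its pullbacks.

\begin{lemma}\label{nonfibered}
For large $n$ there is a finite manifold cover $N\to\mathcal O_n$ with the following property. Let $J'$ be the preimage of $J$, and let $E'$ be its exterior. There are classes $\psi\in H^1(N;\QQ)$ arbitrarily close to $\phi$ which are fibered in $N$ but not in $E'$.
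\end{lemma}

\begin{proof}
By Selberg's lemma and Agol's theorems \cite[Theorem 5.1]{Ag08}, \cite{Ag13}, there is a finite manifold cover $N$ in which $\phi$ is a limit of rational fibered classes. Let $d$ be its degree. Orient $J'$ by lifting the orientation of $J$. Then $\phi$ is positive on every component of $J'$, and $\phi(J')=d/n$. Define a continuous homogeneous function on $H^1(N;\RR)$ by
\[
D(\psi)=x_{E'}(\psi)-x_N(\psi)-\psi(J') .
\]

Suppose that an integral class $\psi$ is positive on every component of $J'$ and is fibered in $E'$. The boundary of the fiber consists of $\psi(J')$ meridians, and capping them off gives a fiber of $N$. So $D(\psi)=0$.

On the other hand, the sphere is a 2-orbifold with three cone points of order $n$. Its preimage in $N$ has Euler characteristic $d(-1+3/n)$ and no sphere components. Hence
\[
D(\phi)\ge d-d\Bigl(1-\frac3n\Bigr)-\frac dn=\frac{2d}n>0 .
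\]
No rational class near $\phi$ is therefore fibered in $E'$.
\end{proof}

\section{Necks}\label{necks}

On $\RR^2$ use coordinates $(v,\theta)$, where $p=e^{v+i\theta}$, and put
\[
q=\frac{|p|^2}{1+|p|^2},\qquad \hat g=\frac{|dp|^2}{1+|p|^2}=q\,(dv^2+d\theta^2).
\]
Let $G$ be a smooth convex function of $v$ which vanishes for $v\le0$ and has $G'\le1$ and $G''\le1$. Put $F(v)=\log(1+e^{2v})+G(v)$. Then $f=F(v)$ is a smooth nonnegative function on $\RR^2$. On $\RR^2\times\RR$ define the complete metric
\[
g_0=dt^2+\cosh^2t\;\hat g .
\]

\begin{lemma}\label{neck}
We have $|\nabla f|_{g_0}\le5$. For an absolute constant $C$, the sectional curvatures of $e^{2f}g_0$ satisfy
\[
-C\le e^{2f}\sec\le-\min\{1/27,\;2(1-q)+G''\}.
\]
\end{lemma}

\begin{proof}
We use $q'=2q(1-q)$, $F'=2q+G'$, and the fact that $q\ge1/2$ wherever $G\neq0$. Hats refer to $\hat g$. We have $|\hat\nabla f|=F'/\sqrt q\le5$. The eigenvalues of $\widehat{\Hess}f$ are
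\[
\frac{F''-(1-q)F'}q=(1-q)\Bigl(2-\frac{G'}q\Bigr)+\frac{G''}q\qquad\text{and}\qquad\frac{(1-q)F'}q .
\]
Both are bounded and nonnegative. The curvature of $\hat g$ is $\hat K=2(1-q)$, and
\[
\kappa:=\hat\Delta f-\hat K=2(1-q)+G''/q .
\]

Consider a plane with $g_0$-unit normal $\nu=a\,\partial_t+\xi$, where $\xi$ is tangent to $\RR^2$. Put $\beta^2=1-a^2$ and $w=\cosh t$. The $g_0$-curvature of the plane is $a^2(\hat K-w'^2)/w^2-\beta^2$. To obtain $e^{2f}\sec$ we add to this
\[
-\Delta f+\Hess f(\nu,\nu)-(\nu f)^2=-\frac{\hat\Delta f}{w^2}+\widehat{\Hess}f(\xi,\xi)-2a\frac{w'}w\,\xi f-(\xi f)^2 .
\]
Let $\xi^\perp$ be $\xi$ rotated by a right angle. Since $|\xi|^2_{\hat g}=\beta^2/w^2$, the result is
\[
-e^{2f}\sec=\frac{a^2\kappa}{\cosh^2t}+(a\tanh t+\xi f)^2+\beta^2+\widehat{\Hess}f(\xi^\perp,\xi^\perp).
\]
All four terms are bounded and nonnegative. Since $|\xi f|\le5\beta$, the Cauchy--Schwarz inequality shows that the middle two add up to at least $(a^2\tanh^2t+\beta^2)/27$. As $a^2/\cosh^2t+a^2\tanh^2t+\beta^2=1$, the whole sum is at least $\min\{\kappa,1/27\}$.
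\end{proof}

For $R>1$, put
\[
x=R\theta,\qquad u=Rv,\qquad z=2Re^{-|t|}/\sqrt q .
\]
The \emph{neck} is the closed set $\{z\ge1\}\subset\RR^2\times\RR$, including the \emph{axis} $\{p=0\}$. It deformation retracts to the plane $t=0$. The set $\{1\le z\le2\}$ has two components, the \emph{collars}, according to the sign of $t$. Each has coordinates $(x,u,z)\in(\RR/2\pi R\ZZ)\times\RR\times[1,2]$, in which
\begin{equation}\label{collar}
g_0=\Bigl(\frac{dz}z+\frac{1-q}R\,du\Bigr)^2+\Bigl(1+\frac{qz^2}{4R^2}\Bigr)^2\,\frac{dx^2+du^2}{z^2}.
\end{equation}
As $R\to\infty$, this converges uniformly in $C^2$ to the hyperbolic metric $(dx^2+du^2+dz^2)/z^2$.

\section{A wild negatively curved manifold}\label{example}

\begin{theorem}\label{wild}
For every profile $k$ with $\int_0^\infty r\,k(r)\,dr<\infty$ there is an orientable 3-manifold with profile $k$ and $-1\le\sec<0$ which has finitely generated fundamental group and is not tame.
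\end{theorem}

\begin{proof}
It is enough to obtain $\sec\ge-C$ for an absolute constant $C$. We can then apply the construction to $Ck(\sqrt C\,r)$ and multiply the metric by $C$.

First we choose $G$. Since $k$ is monotone, the suprema of $e^{2s}k(e^s/10)$ on the intervals $[j,j+1]$, $j\ge0$, are summable. So there is a smooth function $\eta:\RR\to[0,1/27]$ which vanishes on $(-\infty,1]$ and satisfies
\begin{equation}\label{eta}
\int\eta\le1,\qquad \eta(s)\ge e^{2s}k(e^s/10)\quad\text{for large }s .
\end{equation}
Let $G$ solve $G''=\eta(F)$ with $G=0$ for $v\le0$, where $F=\log(1+e^{2v})+G$. For $v\ge0$ we have $F'\ge1$, so $G'\le\int\eta(F)F'\,dv\le1$. Thus section \ref{necks} applies.

Now we build the manifold. Give the complement of $J$ its complete hyperbolic metric. Choose an embedded cusp $\{z\ge1\}$ with metric $(dx^2+dy^2+dz^2)/z^2$, in which the meridian is translation in $x$ by $\lambda$. Identify $E$ with the complement of $\{z>2\}$. The class $\phi$ vanishes on the meridian but not on the cusp. So, with a suitable direction for $y$, a positive multiple $c\phi$ is represented by a closed 1-form $\omega$ equal to $dy$ on $\{z\ge1\}$.

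Take $n$ large, put $R=n\lambda/2\pi$, and apply lemma \ref{nonfibered}. The manifold $E'$ covers $E$, and its meridians are translations in $x$ by $2\pi R$. For $\psi$ close to $\phi$, the class $c\psi$ is represented by a closed form $\omega'$ on $E'$ which is $C^1$-close to $\omega$ and equals $a_j\,dy$ on the $j$th boundary collar, with $a_j$ close to $1$.

Let $\wt E$ be the infinite cyclic cover of $E'$ associated with $\psi$. On it $\omega'=du$ for a proper function $u$, and $|du|+|\nabla du|$ is bounded independently of $n$. Since $\psi$ is nonzero on every component of $J'$, the boundary of $\wt E$ consists of finitely many annuli, say $m$. Each has a collar with coordinates $(x,u,z)\in(\RR/2\pi R\ZZ)\times\RR\times[1,2]$ and metric $(dx^2+a_j^{-2}du^2+dz^2)/z^2$.

Let $M$ be the union of two copies of $\wt E$ and $m$ necks. The two collars of the $i$th neck are identified, by their coordinates, with the $i$th collars in the two copies. Define $g_0$ on $M$ by interpolating between the hyperbolic metric and \eqref{collar} on each collar, using a fixed cutoff function of $z$. The functions $f=F(u/R)$ on the pieces agree on the collars. Give $M$ the metric $g=e^{2f}g_0$. It is complete, since $g_0$ is complete and $f\ge0$.

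We check the curvature. On the copies of $\wt E$, collars included, $g_0$ has curvature as close to $-1$ as we like once $n$ is large and $\psi$ is close to $\phi$. There the gradient and Hessian of $f$ are $O(1/R)$, because $F'$ and $F''$ are bounded. So we may assume that $-2\le e^{2f}\sec\le-1/2$ there. On the rest of $M$, lemma \ref{neck} applies. Hence $-C\le\sec<0$, and $|\nabla f|_{g_0}\le5$ everywhere.

The last inequality says that $e^f$ is 5-Lipschitz for $g$. So wherever $f$ is large, the distance $r$ from a base point is at least $e^f/10$. By lemma \ref{neck} and \eqref{eta}, at such points
\[
\sec\le-e^{-2f}\eta(f)\le-k(e^f/10)\le-k(r).
\]
Where $f$ is bounded, $1-q$ is bounded away from zero, so $\sec$ is bounded above by a negative constant, while $k(r)\to0$. Thus $M$ has profile $k$.

Next we compute the fundamental group. The planes $t=0$ cut $M$ into two halves. Each half is a copy of $\wt E$ with a contractible half-neck attached along every boundary annulus. Its fundamental group is $\pi_1\wt E$ modulo the meridians. This is the group of the infinite cyclic cover of $N$, which is the group $\pi_1S$ of a closed fiber. So $\pi_1M$ is the free product of two copies of $\pi_1S$ and a free group of rank $m-1$. It is finitely generated.

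Finally, we show that $M$ is not tame. The group $H_1(\wt E)$ is finitely generated, since its quotient by $m$ meridians is $H_1(S)$. By \cite[Proposition 6.1]{McM}, the primitive integral multiple of $\psi$ is dual to a connected norm-minimizing surface $P\subset E'$. This surface is incompressible. Let $Q$ be $E'$ cut along $P$. A lift of $P$ splits $\wt E$ in two; let $\wt E_+$ be the half on which $u$ is bounded below. Then
\[
\pi_1\wt E_+=\pi_1Q*_{\pi_1P}\pi_1Q*_{\pi_1P}\cdots .
\]
If this group were finitely generated, then $\pi_1Q$ would be carried by one of the two copies of $P$ in $\partial Q$. Then $Q$ would be a product \cite[Theorem 10.2]{He}, and $\psi$ would be fibered in $E'$. So $\pi_1\wt E_+$ is not finitely generated.

A neck minus its axis is the product of an annulus and an interval. Hence $M$ minus the axes is homeomorphic to the double of $\wt E$, by a homeomorphism preserving $u$, and $u\to-\infty$ at the axes. The double of $\wt E_+$ is therefore a closed submanifold of $M$, bounded by the double of $P$, which is compact. It retracts onto $\wt E_+$, so its fundamental group is not finitely generated. By Tucker's criterion, $M$ is not tame.
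\end{proof}

The planes $t=0$ in this example are totally geodesic and have finite total curvature. Their circles of radius $s$ have length greater than $2\pi s$, so they cannot be cut along short curves as in lemma \ref{short}.

\appendix
\section{Covers branched over a balanced graph}

Here we prove lemma \ref{cat}. Curvature bounds for branched covers go back to Gromov \cite[4.4]{Gr87}, and statements like lemma \ref{sphere} appear in \cite{PP}. We include the details because the edges of $L$ need not continue through its vertices.

\begin{lemma}\label{vertices}
A negatively curved metric can be changed in an arbitrarily small ball about a point so that it stays negatively curved, has curvature $-1$ near the point, and has the same geodesics issuing from the point.
\end{lemma}

\begin{proof}
In normal coordinates $x$, let $g_1$ be the hyperbolic metric, so that $g-g_1=O(|x|^2)$. For any $\epsilon>0$ there is a cutoff function $\chi(|x|)$, equal to $1$ near $0$ and with arbitrarily small support, such that $|x||\chi'|+|x|^2|\chi''|\le\epsilon$. The curvature tensor of $(1-\chi)g+\chi g_1$ differs from the corresponding convex combination of curvature tensors by $O(\epsilon+|x|)$. This metric satisfies the Gauss lemma, because $g$ and $g_1$ do, so the radial lines remain geodesics.
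\end{proof}

\begin{lemma}\label{sphere}
If a finite set $A\subset S^2$ lies in no open hemisphere, then the completion of the universal cover of $S^2-A$ is $\CAT(1)$.
\end{lemma}

\begin{proof}
A minimal subset of $A$ whose convex hull in $\RR^3$ contains the origin has two, three or four points. It is the vertex set of a decomposition of $S^2$ into two hemispheres or four convex triangles, with sides of length at most $\pi$. Insert the other points of $A$ one at a time. If a point lies on a side, subdivide that side. Otherwise join it to the vertices of the cell containing it. We obtain a decomposition into convex cells with vertex set $A$ and sides of length at most $\pi$.

The completed universal cover consists of copies of these cells glued along their sides in the pattern of a tree. By Reshetnyak's gluing theorem \cite[II.11.1]{BH}, the unions over finite subtrees are $\CAT(1)$, and each is isometrically embedded in the larger ones. So the whole space is $\CAT(1)$.
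\end{proof}

\begin{proof}[Proof of lemma \ref{cat}]
For a small ball $B$ about a point of $L$, let $\hat B$ be the completion of the universal cover of $B-L$. If the center is interior to an edge, then $\hat B$ is branched along a geodesic. Its tangent cones along the branch line are products of $\RR$ with a cone of infinite angle, which are $\CAT(0)$. So it has the same local upper curvature bounds as $B$, by Allcock's theorem \cite[Theorem 1.2]{Al}. If the center is a vertex, then $\hat B$ is a ball in the hyperbolic cone over the space in lemma \ref{sphere}, and so it is $\CAT(-1)$ \cite[II.3.14]{BH}. In both cases the part of $\hat B$ not lying over $L$ is contractible, being the universal cover of the aspherical space $B-L$.

A point added to $V$ in its metric completion has a neighborhood $\hat B/H$. Here $H\le\pi_1(B-L)$ is the subgroup defining the corresponding sheet of $V$. These charts are compatible, because at a vertex the meridian of each edge has infinite order in $\pi_1(B-L)$. Together with the manifold charts of $V$, they define a complete Hausdorff groupoid of local isometries of nonpositive curvature.

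Such a groupoid is developable \cite[III.$\mathcal G$.2.15]{BH}. That is, it comes from an isometric group action on a complete $\CAT(0)$ space $Y$ which is locally isometric to the charts. Let $Y^\circ$ be the part of $Y$ lying over $V$. Every point of $Y$ has arbitrarily small balls about it which meet $Y^\circ$ in a contractible set. So $Y^\circ\to Y$ is a weak homotopy equivalence. Thus $Y^\circ$ is contractible and is the universal cover $\wt V$, and the acting group is $\pi_1V$. This proves (2).

The local isometry $\wt V\to X$ extends to a 1-Lipschitz map, chart by chart. Finally, the closed unit ball about $y$ is convex and is locally $\CAT(-k(\rho(y)+2))$. The Cartan--Hadamard theorem \cite[II.4.1]{BH} gives (1).
\end{proof}

\end{document}
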